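\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ei}{\mathcal{E}_\infty}
\newcommand{\Ev}{\mathrm{Ev}}
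\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator{\NSym}{NSym}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Be}{Be}
\DeclareMathOperator*{\colim}{colim}

\title{A topological model for cellular normed motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the category of $p$-complete cellular normed motivic spectra over $\CC$ in terms of even $\Ei$-rings alone. In particular, the even filtration of every $\Ei$-ring is a normed motivic spectrum, and the even filtration of the free $\Ei$-ring on a sphere is a $\tau$-completed free normed spectrum.
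\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By theorems of Pstr\c{a}gowski \cite{Pst} and Gheorghe--Isaksen--Krause--Ricka \cite{GIKR}, the $p$-complete cellular motivic spectra over $\CC$ can be described without algebraic geometry, as modules over a filtered spectrum built from $\MU$. This description accounts for the smash product. It does not account for the norms of Bachmann--Hoyois \cite{norms}, which come from Weil restriction along finite \'etale covers of arbitrary smooth varieties. Yet it is the norms that give the motivic power operations and the splitting theorem of Bachmann--Elmanto--Heller \cite{colimits,operations,splitting}.

We prove that the norms are topological as well. They are the structure carried by the towers $\tau_{\ge 2\star}B$, where $B$ is an $\Ei$-ring with no odd homotopy groups. Write $\cN$ for the category of $p$-complete cellular normed spectra over $\CC$. Call an object \emph{even} if its bigraded homotopy is polynomial in $\tau$ over the part in degrees $(2*,*)$.

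\begin{theorem}[see Theorem \ref{thm:even}]\label{thm:intro-even}
Betti realization is an equivalence from the even objects of $\cN$ to the $p$-complete even $\Ei$-rings.
\end{theorem}

There is no flatness, connectivity or finiteness hypothesis here. Passing to limits, we reach the even filtration of Hahn--Raksit--Wilson \cite{HRW}.

\begin{theorem}[see Theorem \ref{thm:filtration}]\label{thm:intro-fil}
The $p$-complete even filtration lifts to a functor $\MM$ from $\Ei$-rings to $\cN$. For every $n\in\Z$ there is an equivalence of normed spectra
\[ \NSym(S^{n,\lceil n/2\rceil})^\wedge_\tau \simeq \MM(\Sym S^n). \]
For $n\ge 0$ the $\tau$-completion can be omitted.
\end{theorem}

For example, the spectrum $\mathrm{mmf}$ of motivic modular forms is normed, and so is the motivic filtration on $\mathrm{THH}$ of a quasisyntomic ring. In the other direction, the even filtration of $\bigvee_m \Sigma^\infty_+B\Sigma_m$ is the motivic spectrum $\bigvee_m\Sigma^\infty_+B_{\text{\'et}}\Sigma_m$. Our main result describes all of $\cN$.

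\begin{theorem}[see Theorem \ref{thm:model}]\label{thm:intro-model}
There is an algebraic theory $\cL$, defined using only $\Ei$-rings and natural operations on the towers $\tau_{\ge2\star}B$ of even ones, whose category of $p$-complete loop-preserving models is equivalent to $\cN$.
\end{theorem}

The proofs rest on a splitting result (Theorem \ref{thm:splitting}): a normed spectrum which has only even normed cells, and whose realization is even, is a retract of a wedge of shifts of $\MGL$. The difficulty is that extended powers of even spheres have cells of very negative Chow degree. We show that these cells are invisible at every finite chromatic height, and that this is enough.

The closest earlier work is that of Bachmann--Burklund--Dundas--{\O}stv{\ae}r \cite{BBDO}. Starting from the calculations in \cite[\S3]{splitting}, they determine the operations on cellular normed $\mathrm{H}\mathbb{F}_2/\tau$-algebras and show that such an algebra has an underlying derived algebra. Bachmann--Hopkins \cite{BHop} identify cellular normed $\mathrm{H}\mathbb{F}_p$-algebras with derived algebras in characteristic $p$. Our results are over the sphere, and do not reduce modulo $\tau$. A theory of synthetic $\Ei$-rings has been announced by Devalapurkar--Hahn--Raksit--Senger (see \cite[\S5]{Antieau}). We expect it to be closely related to $\cL$, but we make no comparison. We prove nothing about non-cellular spectra or other base schemes.

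\subsection*{Outline of the paper}
In \S\ref{sec:chow} we recall the structure of the cellular category. In \S\ref{sec:powers} we study extended powers one height at a time, and deduce that certain $\MGL$-linear maps are determined by their realizations. The splitting result is proved in \S\ref{sec:cells}, and Theorem \ref{thm:intro-even} in \S\ref{sec:even}. In \S\ref{sec:model} we recover normed spectra from their even points, which gives the other two theorems. Appendix \ref{app} collects formal properties of extended powers.

\subsection*{Notation and conventions}
Categories are $\infty$-categories. We fix a prime $p$. Except in Appendix \ref{app} and where we say otherwise, all spectra, smash products and colimits are $p$-completed. We put $T=S^{2,1}$, and let $\cC\subset\SH(\CC)^\wedge_p$ be the localizing subcategory generated by the $T^w$ for $w\in\Z$. Limits are formed in $\cC$. We write $\CAlg$ for the category of $p$-complete $\Ei$-rings and $\Sym$ for the free $\Ei$-ring.

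The motivic extended powers of \cite{colimits} are denoted $D_m$, so that the free normed spectrum is $\NSym=\bigvee_m D_m$. We abbreviate the cyclic extended power $D_{C_p}$ to $D$, and write $D^{\MGL}$ for its analog on $\MGL$-modules.

The \emph{Chow degree} of $\pi_{a,w}$ is $a-2w$. We write $E\ge c$ (respectively $E\le c$) if $\pi_{**}E$ is concentrated in Chow degrees $\ge c$ (respectively $\le c$). A \emph{twist} of $E$ is an object $T^w\wedge E$. We let $v_n$ be the coefficient of $x^{p^n}$ in the $p$-series of the universal formal group law, and $I_n=(p,v_1,\dots,v_{n-1})$.

\section{Chow degrees}\label{sec:chow}

We use the following facts; see \cite{Pst}, \cite{GIKR} and \cite[Appendix C]{BHS}.
\begin{enumerate}[(C1)]
\item There is a class $\tau\in\pi_{0,-1}\1$ such that $\pi_{**}\MGL=(\pi_*\MU)[\tau]$, with $\pi_{2w}\MU$ placed in bidegree $(2w,w)$. The homotopy of $\1/(p,\tau)$ is the Adams--Novikov $E_2$-term of the Moore spectrum, with $\mathrm{Ext}^s$ in Chow degree $-s$. In particular $\1/(p,\tau)\le0$.
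\item Betti realization $\Be$ is symmetric monoidal, takes $\MGL$ to $\MU$, and identifies $\cC[\tau^{-1}]$ with $p$-complete spectra. The spectra $F^wE=\map(S^{0,w},E)$ and the maps $\tau\colon F^wE\to F^{w-1}E$ form a lax symmetric monoidal functor $F^\star$ from $\cC$ to filtered spectra, with colimit $\Be$.
\end{enumerate}
The functor $F^\star$ is conservative and preserves limits and colimits.

\begin{lemma}\label{lem:range}
If $E/\tau\le0$, then $\pi_{2w+c,w}E\to\pi_{2w+c}\Be E$ is bijective for all $c\ge-1$.
\end{lemma}
\begin{proof}
The class $\tau$ has Chow degree $2$. By the long exact sequence, multiplication by $\tau$ from Chow degree $c$ to Chow degree $c+2$ is bijective for $c\ge-1$. Thus each homotopy group of the system $F^\star E$ is constant from the stated range onwards. In particular the uncompleted colimit is already $p$-complete, and so it is $\Be E$.
\end{proof}

\begin{definition}
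We call $E\in\cC$ \emph{even} if $E\ge0$ and $E/\tau\le0$. We call $E$ \emph{coconnective} if $E/(p,\tau)\le0$.
\end{definition}

By Lemma \ref{lem:range}, $E$ is even if and only if $\Be E$ is even and $F^\star E\simeq\tau_{\ge2\star}\Be E$. This agrees with the definition in the introduction. Even objects are $\tau$-complete. If $E$ is coconnective then $E/\tau\le0$, because a derived $p$-complete group which vanishes modulo $p$ is zero.

For $k\ge0$, let $\cC^-_k\subset\cC$ be the closure of $0$ and the objects $\Sigma^{-j}T^w$, $0\le j\le k$, under extensions, retracts and filtered colimits. Define $\cC^-$ in the same way, allowing all $j\ge0$. Then $\cC^-_k\wedge\cC^-_l\subset\cC^-_{k+l}$, and $\cC^-$ is closed under smash products. Coconnective objects are closed under extensions, retracts, filtered colimits, twists and desuspension. Hence they are closed under smashing with objects of $\cC^-$. By (C1), every object of $\cC^-$ is coconnective.

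\section{Extended powers at finite height}\label{sec:powers}

The object $D(T^w)$ is the Thom spectrum of $w$ times the regular representation over $B\mu_p$ \cite{colimits}. Recall that $B\mu_p$ is the complement of the zero section in $\cO(p)$ over $\PP^\infty$, and that the regular representation is pulled back from a sum $V$ of $p$ line bundles on $\PP^\infty$. This gives a cofiber sequence
\begin{equation}\label{eq:gysin}
D(T^w)\to \mathrm{Th}_{\PP^\infty}(wV)\to\mathrm{Th}_{\PP^\infty}(wV+\cO(p)).
\end{equation}
For mod $2$ motives, the next lemma follows from \cite[\S3]{splitting}; see also \cite[\S2]{BBDO}.

\begin{lemma}\label{lem:cellular}
We have $D(\cC^-_k)\subset\cC^-_{pk+1}$. The functors $D_m$ and $\NSym$ preserve $\cC$ and $\cC^-$.
\end{lemma}
\begin{proof}
The two Thom spectra in \eqref{eq:gysin} lie in $\cC^-_0$, so $D(T^w)\in\cC^-_1$. Apply Lemma \ref{lem:cofiber} to $\Sigma^{-1}X\to0\to X$. It shows that $D(\Sigma^{-1}X)$ is a finite extension of $\Sigma^{-1}D(X)$ and of objects $\Sigma^{-i}X^{\wedge p}$ with $2\le i\le p$. By induction $D(\Sigma^{-j}T^w)\in\cC^-_{pj+1}$.

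The class of $X\in\cC^-_k$ with $D(X)\in\cC^-_{pk+1}$ is closed under retracts and filtered colimits, and under extensions by Lemma \ref{lem:cofiber}. So it is all of $\cC_k^-$. The same argument shows that $D$ preserves $\cC^-$. Using Lemma \ref{lem:cofiber} for fibers and cofibers too, we see that $D$ preserves $\cC$. Lemma \ref{lem:sylow} now gives the claims for $D_m$, and hence for $\NSym$.
\end{proof}

Thus $\NSym$ is a monad on $\cC$, and $\cN$ is its category of algebras.

For $n\ge1$ and an $\MGL$-module $N$ in $\cC$, put $K_n(N)=N[v_n^{-1}]/I_n$.

\begin{lemma}\label{lem:height}
The class of $\MGL$-modules $N$ in $\cC$ with $K_n(N)\ge0$ is closed under $\wedge_{\MGL}$ and $D^{\MGL}$.
\end{lemma}
\begin{proof}
First we show that $D^{\MGL}$ preserves $K_n$-equivalences. By Lemma \ref{lem:cofiber}, it suffices to see that it preserves $K_n$-acyclic objects. Let $Z$ be acyclic, and put $Z_1=Z$ and $Z_{i+1}=\fib(Z_i\to Z_i[v_i^{-1}])$. Then $Z_n$ is acyclic and is torsion for $v_1,\dots,v_{n-1}$, so $Z_n[v_n^{-1}]=0$. Hence $Z$ is a finite extension of modules, each of which is either $v_i$-periodic for some $i<n$ or $v_n$-torsion. By Lemma \ref{lem:localization}, $D^{\MGL}$ preserves each of these properties, and each implies acyclicity. By Lemma \ref{lem:cofiber} again, $D^{\MGL}(Z)$ is acyclic.

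Now suppose that $K_n(N)\ge0$. The map
\[ N\to N':=\lim_k N[v_n^{-1}]/(p^k,v_1^k,\dots,v_{n-1}^k) \]
is a $K_n$-equivalence. The terms of the tower and the fibers of its transition maps are finite extensions of twists of $K_n(N)$. Hence $N'\ge0$, and we may replace $N$ by $N'$. Since $\MGL\ge0$, a module which is $\ge0$ is a sifted colimit of finite sums of twists of $\MGL$. The class in the lemma is closed under colimits, so this proves the claim for $\wedge_{\MGL}$.

For $D^{\MGL}$, the same remark and formula \eqref{eq:sum} reduce us to showing that $K_n(\MGL\wedge D(T^w))\ge0$. By \eqref{eq:gysin} and the Thom isomorphism, $\MGL\wedge D(T^w)$ is a twist of the fiber of the cap product
\[ [p](x)\colon\MGL\wedge\PP^\infty_+\to T\wedge\MGL\wedge\PP^\infty_+. \]
After applying $K_n$, source and target are $\ge0$, and $[p](x)$ is $x^{p^n}$ times an invertible power series. So the map is surjective on homotopy groups, and its fiber is $\ge0$.
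\end{proof}

\begin{definition}
An object $X\in\cC$ is \emph{good} if it lies in $\cC^-_k$ for some $k$, and $K_n(\MGL\wedge X)\ge0$ for all $n\ge1$. We write $\cG$ for the closure of the good objects under colimits and extensions.
\end{definition}

Finite sums of the $T^w$ are good. By Lemmas \ref{lem:cellular}, \ref{lem:height} and \ref{lem:sylow}, good objects are closed under smash products and all $D_m$. It follows that $\cG$ is closed under smash products, and that it contains $D_m(P)$ for every sum $P$ of objects $T^w$.

\begin{proposition}\label{prop:rigid}
For $X\in\cG$ and $Y\in\cC^-$, Betti realization induces an equivalence
\[ \Map_{\MGL}(\MGL\wedge X,\MGL\wedge Y)\simeq\Map_{\MU}(\MU\wedge\Be X,\MU\wedge\Be Y). \]
\end{proposition}
\begin{proof}
Put $N=\MGL\wedge X$ and $Z=\MGL\wedge(Y[\tau^{-1}]/Y)$. By (C2) it is enough to show that $\map_{\MGL}(N,Z)$ has homotopy only in degrees $\le-2$. This condition is stable under colimits and extensions in $X$. So we may assume that $X$ is good, say $X\in\cC^-_k$.

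By (C1), the homotopy of $\MGL/(I_n,\tau)$ lies in Chow degree $0$. Hence $\MGL/(I_n,\tau)\wedge Y\le0$. The object $Z/I_n$ has an exhaustive filtration with layers $\Sigma^{0,j}\MGL/(I_n,\tau)\wedge Y$ for $j\ge1$. Therefore
\begin{equation}\label{eq:depth}
Z/I_n\le-2\quad\text{for all }n\ge1.
\end{equation}

For the rest of the proof we do not complete colimits. Let $\cD$ be the category of modules over the $p$-completed $\MGL$ generated by its twists under colimits and desuspensions. Since $\MGL\ge0$, the conditions $\ge0$ and $\le0$ define a $t$-structure on $\cD$. Put $v_0=p$, $\Gamma_0=\mathrm{id}$ and $\Gamma_{n+1}=\fib(\Gamma_n\to\Gamma_n[v_n^{-1}])$. Thus $\Gamma_n$ is the right adjoint to the inclusion of the $I_n$-torsion modules. For $n\ge1$, the module $\Sigma^n\Gamma_nN$ is a filtered colimit of finite extensions of twists of $N/I_n$, and similarly for $Z$. So these modules lie in $\cD$. From \eqref{eq:depth}, the goodness of $X$ and the bound $N/p\ge -k$ we get
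\[ \Gamma_nZ\le-n-2,\qquad (\Gamma_nN)[v_n^{-1}]\ge-n,\qquad \Gamma_1N\ge-k-1. \]
The last two bounds show by induction that $\Gamma_nN\ge-k-1$ for $1\le n\le k+1$.

Put $N_n=(\Gamma_nN)[v_n^{-1}]$ for $1\le n\le k$, and $N_{k+1}=\Gamma_{k+1}N$. Then $\Gamma_1N$ is a finite extension of the $N_n$, and each $N_n$ is $I_n$-torsion with $N_n\ge-n$. Hence
\[ \map_{\MGL}(N_n,Z)\simeq\map_{\MGL}(N_n,\Gamma_nZ) \]
has homotopy only in degrees $\le-2$. The same then holds for $\map_{\MGL}(\Gamma_1N,Z)$. This spectrum is $\map_{\MGL}(N,Z)$, because $Z$ is $p$-complete.
\end{proof}

\begin{remark}
Lemma \ref{lem:height} is a motivic form of the evenness of the Morava $K$-theory of symmetric groups \cite{HKR}. The passage from all finite heights to cobordism follows the philosophy of Ravenel--Wilson--Yagita \cite{RWY}. Our argument plays support against depth, as in the construction of perverse coherent sheaves.
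\end{remark}

\section{Splitting normed spectra with even cells}\label{sec:cells}

Pushouts in $\cN$ are relative smash products, and limits and sifted colimits are computed in $\cC$ \cite[Proposition 7.6]{norms}. Betti realization gives a functor $\Be\colon\cN\to\CAlg$ which preserves colimits and takes $\NSym(X)$ to $\Sym(\Be X)$; see Appendix \ref{app}.

Let $A\in\cN$ and let $x\colon\Sigma^{-1}X\to A$ be a map in $\cC$. We write $A\sslash x$ for the pushout of $A\leftarrow\NSym(\Sigma^{-1}X)\to\1$, where the two maps are adjoint to $x$ and $0$. We say that it is obtained by \emph{attaching $X$} to $A$.

\begin{lemma}\label{lem:attach}
The $A$-module $A\sslash x$ has an exhaustive filtration which starts with $A$ and has layers $A\wedge D_m(X)$, $m\ge0$.
\end{lemma}
\begin{proof}
The algebra $F=\NSym(\Sigma^{-1}X)$ is graded by arity, with $F_0=\1$. We filter the graded $F$-module $N^0=\1$. Given $N^m$ concentrated in arities $\ge m$, let $N^{m+1}$ be the cofiber of $F\wedge N^m_m\to N^m$. It is concentrated in arities $\ge m+1$. The fibers of the maps $N^0\to N^{m+1}$ form an exhaustive filtration of $\1$ with layers $F\wedge N^m_m$. Applying $\1\wedge_F-$ identifies $N^m_m$ with the arity $m$ part of $\1\wedge_F\1\simeq\NSym(X)$, which is $D_m(X)$. Now apply $A\wedge_F-$.
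\end{proof}

Below we \emph{kill} all homotopy groups of an algebra in a given set of degrees. This means that we attach one cell for every class in those degrees, and repeat $\omega_1$ times. An $\omega_1$-filtered colimit of $p$-complete spectra needs no further completion, so the result has no homotopy in the given degrees.

\begin{definition}
An object of $\cN$ \emph{has even cells} if it is obtained from $\1$ by a transfinite sequence of attachments of sums of objects $T^w$. We define $\Ei$-rings with even cells in the same way, using the spheres $S^{2w}$.
\end{definition}

By Lemma \ref{lem:attach} and transfinite induction, the underlying object of a normed spectrum with even cells lies in $\cG\cap\cC^-$.

\begin{lemma}\label{lem:cells}
Let $A,E\in\cN$, where $A$ has even cells and $E/\tau\le0$. Then
\[ \Map_{\cN}(A,E)\simeq\Map_{\CAlg}(\Be A,\Be E). \]
Moreover, $\Be$ is an equivalence from normed spectra with even cells to $\Ei$-rings with even cells.
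\end{lemma}
\begin{proof}
Both sides of the formula take colimits in $A$ to limits. They agree for $A=\NSym(\Sigma^{-1}T^w)$ by Lemma \ref{lem:range}. This proves the formula. Normed spectra with even cells are coconnective, so $\Be$ is fully faithful on them. By Lemma \ref{lem:range}, every attaching map $S^{2w-1}\to\Be A$ lifts to $\Sigma^{-1}T^w\to A$. Essential surjectivity follows by transfinite induction.
\end{proof}

The next lemma is topological. Its input is Wilson's theorem \cite{Wilson} that the integral homology of the (uncompleted) space $W=\Omega^\infty\Sigma^2\MU$ is free and concentrated in even degrees. The use of such spaces to cover even rings is taken from \cite{HRW}.

\begin{lemma}\label{lem:wilson}
Let $R\in\CAlg$ be even and have even cells. Then the $\MU$-module $\MU\wedge R$ is a retract of a sum of even shifts of $\MU$.
\end{lemma}
\begin{proof}
Let $\MUP$ be the periodic complex cobordism $\Ei$-ring, and put $R'=\MUP\wedge R$. As $\MU\wedge R$ is a retract of $R'$, it is enough to prove the claim for $R'$. Since $R$ is complex orientable, the uncompleted smash product is even, and each of its homotopy groups is a direct sum of homotopy groups of $R$. Such a sum embeds in a product of derived $p$-complete groups, so it receives no nonzero map from $\mathbb{Q}_p/\Z_p$. Hence the completion $R'$ is even too.

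Let $x\in\pi_2R'=\pi_2\,\mathrm{gl}_1R'$. The spectrum $\mathrm{gl}_1R'$ is even, so $x$ extends to a map $\Sigma^2\MU\to\mathrm{gl}_1R'$. The adjoint $\Ei$-map $\Sigma^\infty_+W\to R'$ has $x$ in the image of $\pi_2$. Together these maps give a map of $\MUP$-algebras
\[ U:=\MUP\wedge\bigwedge_{x\in\pi_2R'}\Sigma^\infty_+W\to R'. \]
It is surjective on $\pi_2$, and so on all homotopy groups by periodicity. By Wilson's theorem $U$ is a sum of copies of $\MUP$. It follows that the fiber of $U\to R'$ is even. The $\MUP$-algebra $R'$ is built from even cells, and the obstruction to extending a section over a cell lies in an odd homotopy group of this fiber. So $U\to R'$ has a section.
\end{proof}

\begin{theorem}\label{thm:splitting}
Let $A\in\cN$ have even cells, and suppose that $\Be A$ is even. Then the underlying spectrum of $A$ is a retract of a sum of twists of $\MGL$. In particular $A$ is even.
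\end{theorem}
\begin{proof}
By Lemma \ref{lem:wilson}, there is a sum $P$ of objects $T^w$ such that $\MU\wedge\Be A$ is a retract of $\MU\wedge\Be P$. Both $A$ and $P$ lie in $\cG\cap\cC^-$. By Proposition \ref{prop:rigid}, the inclusion and the retraction lift to maps
\[ \MGL\wedge A\to\MGL\wedge P\to\MGL\wedge A, \]
and the composite is homotopic to the identity.

By Lemma \ref{lem:range}, $A$ has no homotopy in Chow degree $-1$. So there is no obstruction to extending the canonical class in $A^{2,1}(\PP^1)$ over $\PP^\infty$, and $A$ is orientable. Hence there is a map of homotopy rings $\MGL\to A$ \cite{PPR}, and $A$ is a retract of $\MGL\wedge A$. This proves the first claim. It shows that $A\ge0$, and we already know that $A$ is coconnective.
\end{proof}

\section{Even normed spectra}\label{sec:even}

\begin{theorem}\label{thm:even}
Betti realization restricts to an equivalence from the even objects of $\cN$ to the even objects of $\CAlg$.
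\end{theorem}

We denote the inverse by $\nu$. Thus $F^\star\nu B\simeq\tau_{\ge2\star}B$.

\begin{proof}
It is enough to treat the objects whose homotopy groups have cardinality at most $\kappa$, for each infinite cardinal $\kappa$ with $\kappa^{\aleph_0}=\kappa$. The constructions below preserve this bound, and we impose it tacitly. We call a map of even rings a \emph{surjection} if it is surjective on homotopy groups.

Let $\cW$ be the category of even $\Ei$-rings with even cells. By Lemma \ref{lem:cells} and Theorem \ref{thm:splitting}, each $R\in\cW$ has a functorial lift to an even normed spectrum $\tilde R$ with even cells. We need three properties of $\cW$.
\begin{enumerate}[(a)]
\item It is closed under binary coproducts. Indeed, by Theorem \ref{thm:splitting}, $R\wedge R'$ is a retract of a sum of even shifts of $\MU\wedge\MU$.
\item Every even ring $B$ receives a surjection from an object of $\cW$. To build one, start with the free ring on all homotopy classes of $B$ and kill the odd homotopy. The map to $B$ extends at each step.
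\item For $R\in\cW$ and a surjection $B_0\to B$ of even rings, $\Map(R,B_0)\to\Map(R,B)$ is surjective on $\pi_0$. This holds because the fiber of $B_0\to B$ is even.
\end{enumerate}
For an even ring $B$, define
\[ \nu B=\colim_{R\in\cW_{/B}}\tilde R\in\cN. \]
By (a) and (b) the indexing category is nonempty and has binary coproducts, so it is sifted. Therefore the colimit is computed in $\cC$, and $\nu B\ge0$. The natural map $\Be\nu B\to B$ thus induces maps
\begin{equation}\label{eq:compare}
F^w\nu B\to\tau_{\ge2w}B.
\end{equation}
Fix $w$, and let $Q(B)$ be the cofiber. It is $2w$-connective. It vanishes for $B\in\cW$, since then $\nu B=\tilde B$ is even. We claim that it always vanishes.

Choose a surjection $B_0\to B$ with $B_0\in\cW$, and let $B_\bullet$ be its \v{C}ech nerve. Then $\pi_*B_\bullet$ is the \v{C}ech nerve of $\pi_*B_0\to\pi_*B$. So the rings $B_i$ are even, and $|\tau_{\ge2w}B_\bullet|\simeq\tau_{\ge2w}B$. By (c), we have $|\Map(-,B_\bullet)|\simeq\Map(-,B)$ as presheaves on $\cW$. The spectrum $F^w\nu B$ is the value on $\Map(-,B)$ of the colimit-preserving extension of $R\mapsto F^w\tilde R$ to presheaves. Hence also $|F^w\nu B_\bullet|\simeq F^w\nu B$. We conclude that $Q(B)\simeq|Q(B_\bullet)|$, where $Q(B_0)=0$. So if $Q$ is $j$-connective on all even rings, then it is $(j+1)$-connective on all even rings. This proves the claim.

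As \eqref{eq:compare} is an equivalence for all $w$, the object $\nu B$ is even and $\Be\nu B\simeq B$. Conversely, let $E\in\cN$ be even. By Lemma \ref{lem:cells}, we have $\Map(\tilde R,E)\simeq\Map(R,\Be E)$ for $R\in\cW$. This gives a natural map $\nu\Be E\to E$, whose realization is the equivalence just found. A map between even objects which realizes to an equivalence is an equivalence.
\end{proof}

\begin{remark}
Since $\MGL$ is even, the space of normed maps from $\MGL$ to an even normed spectrum $E$ is the space of $\Ei$-orientations $\MU\to\Be E$.
\end{remark}

In \cite{GIKR}, a spectrum $R$ is assigned the object $\Gamma_\star R=\Tot\tau_{\ge2\star}(R\wedge\MU^{\wedge\bullet+1})$ of $\cC$, and $\mathrm{mmf}$ is defined as $\Gamma_\star\mathrm{tmf}$.

\begin{corollary}\label{cor:mmf}
If $R$ is an $\Ei$-ring with $\MU\wedge R$ even, then $\Gamma_\star R$ is naturally a normed spectrum. In particular $\mathrm{mmf}$ is normed.
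\end{corollary}
\begin{proof}
The rings $B^\bullet=R\wedge\MU^{\wedge\bullet+1}$ are even, so $\Tot\nu B^\bullet$ is a normed spectrum. It remains to identify $\nu B^\bullet$ with the objects $\tau_{\ge2\star}B^\bullet\in\cC$ in the definition of $\Gamma_\star R$. By construction and Theorem \ref{thm:splitting}, $\nu B^i$ is built from the $T^w$ by colimits and extensions. By Lemma \ref{lem:range}, the space of maps from such an object to an even object is computed after realization. So the identity of $B^\bullet$ lifts to a map $\nu B^\bullet\to\tau_{\ge2\star}B^\bullet$, which is an equivalence.
\end{proof}

\section{Normed spectra and the even filtration}\label{sec:model}

As in \cite{HRW}, let $\Ev\subset\CAlg$ be the category of even rings with bounded $p$-power torsion. For $A\in\cN$ and an accessible functor $\cX\colon\Ev\to\Spc$, put
\[ (\Spec A)(B)=\Map_\cN(A,\nu B),\qquad \cO(\cX)=\lim_{B\in\Ev,\ x\in\cX(B)}\nu B\in\cN. \]
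The limit exists because an accessible functor is a small colimit of corepresentable ones. The functor $\Spec A$ is accessible, since $\nu$ preserves $\omega_1$-filtered colimits. By definition
\begin{equation}\label{eq:adjunction}
\Map_\cN(A,\cO(\cX))\simeq\Map(\cX,\Spec A).
\end{equation}
The next result is modelled on To\"en's theory of affine stacks \cite{Toen}. For functors on even rings in relation to the even filtration, see also \cite{Gregoric}.

\begin{proposition}\label{prop:points}
If $A\in\cN$ is coconnective, then $A\to\cO(\Spec A)$ exhibits its target as the $\tau$-completion of $A$.
\end{proposition}
\begin{proof}
The target is a limit of $\tau$-complete objects. So we must show that
\[ H(A):=\fib(A\to\cO(\Spec A))/\tau \]
vanishes. We have $H(A)\le0$, because $A/\tau\le0$ and $\nu B/\tau\le0$ for all $B$.

Form $A\to A^0$ by killing all homotopy in negative Chow degrees. The objects attached lie in $\cC^-$. By Lemmas \ref{lem:attach} and \ref{lem:cellular}, the $A$-modules $A^0$ and $A^0/A$ are built by extensions and filtered colimits from modules $A\wedge X$ with $X\in\cC^-$. Such modules are coconnective and are closed under $\wedge_A$. In particular $A^0$ is coconnective and $A^0\ge0$. So $A^0$ is even, and its homotopy has no $p$-torsion. By Theorem \ref{thm:even}, $\Spec A^0$ is corepresented by $\Be A^0\in\Ev$, and $H(A^0)=0$.

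Let $A^\bullet$ be the Amitsur complex of $A\to A^0$. Its terms are coconnective. The fiber of $A\to\Tot^mA^\bullet$ is the $(m+1)$-fold smash power of $\Sigma^{-1}A^0/A$ over $A$ \cite[Proposition 2.14]{MNN}. Modulo $\tau$ this is $\le-m-1$. Hence $A/\tau\simeq\Tot A^\bullet/\tau$.

For $B\in\Ev$, every map $A\to\nu B$ extends to $A^0$, because $\nu B\ge0$. So $\Spec A^0\to\Spec A$ is objectwise surjective on $\pi_0$. Its \v{C}ech nerve is $\Spec A^\bullet$, and therefore $\Spec A\simeq|\Spec A^\bullet|$. By \eqref{eq:adjunction}, $\cO(\Spec A)\simeq\Tot\cO(\Spec A^\bullet)$.

We have shown that $H(A)\simeq\Tot H(A^\bullet)$ with $H(A^0)=0$. So if $H\le c$ on all coconnective algebras, then $H\le c-1$ on all of them. Hence $H=0$.
\end{proof}

For $R\in\CAlg$, define
\[ \MM(R)=\cO(\Map_{\CAlg}(R,-))=\lim_{R\to B,\ B\in\Ev}\nu B. \]

\begin{theorem}\label{thm:filtration}
\leavevmode
\begin{enumerate}
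\item The filtered spectrum $F^\star\MM(R)$ is the $p$-complete even filtration of $R$.
\item Suppose that $A\in\cN$ has even cells, or that $A=\NSym(S^{n,\lceil n/2\rceil})$ for some $n\in\Z$. Then there is a natural map $A\to\MM(\Be A)$ in $\cN$ which is a $\tau$-completion.
\item For $n\ge0$ we have $\NSym(S^{n,\lceil n/2\rceil})\simeq\MM(\Sym S^n)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Since $F^\star$ preserves limits, $F^\star\MM(R)\simeq\lim_{R\to B}\tau_{\ge2\star}B$. This is the definition in \cite{HRW}.

(2) The sphere $S^{n,\lceil n/2\rceil}$ has the form $T^w$ or $\Sigma^{-1}T^w$. So in both cases $A\in\cC^-$. By Lemmas \ref{lem:cells} and \ref{lem:range}, we have $\Spec A\simeq\Map_{\CAlg}(\Be A,-)$. Now apply Proposition \ref{prop:points}.

(3) For $n\ge0$ the sphere $S^{n,\lceil n/2\rceil}$ is a suspension spectrum, and hence so are its extended powers. By Morel's connectivity theorem \cite{Morel}, $F^wA$ is $w$-connective for $A=\NSym(S^{n,\lceil n/2\rceil})$. So $\lim_wF^wA=0$, which means that $A$ is $\tau$-complete.
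\end{proof}

\begin{remark}
The even filtration on $\mathrm{THH}$ of a quasisyntomic ring is the filtration of Bhatt--Morrow--Scholze \cite{HRW}. By (1) it underlies a normed motivic spectrum. For an example of (2), note that $\eta\in\pi_{1,1}\1$ has Chow degree $-1$. So the universal normed spectrum $\1\sslash\eta$ with $\eta=0$ has even cells, and its $\tau$-completion is the even filtration of the universal $\Ei$-ring with $\eta=0$.
\end{remark}

\subsection{The theory of even operations}
For an accessible functor $\cX\colon\Ev\to\Spc$, consider the $\Ei$-ring
\[ \cO^{\mathrm{top}}(\cX)=\colim_{w\to-\infty}\ \lim_{B\in\Ev,\ x\in\cX(B)}\tau_{\ge2w}B. \]
Let $\cT$ be the category of triples $(\cX,R,\alpha)$, where $R\in\CAlg$ and $\alpha\colon R\to\cO^{\mathrm{top}}(\cX)$ is a ring map. Morphisms are contravariant in $\cX$, covariant in $R$, and compatible with $\alpha$. (The ring $R$ records what is lost in $\tau$-completion.)

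\begin{definition}
Given a finite family of pairs of integers $(k_i,w_i)$ with $k_i\ge0$, put
\[ \cX(B)=\prod_i\Map(S^{2w_i-k_i},\tau_{\ge2w_i}B),\qquad R=\Sym\Big(\bigvee_iS^{2w_i-k_i}\Big), \]
and let $\alpha$ send the generators of $R$ to the tautological classes. We write $\cL\subset\cT$ for the full subcategory on these triples, and $L_{k,w}$ for the triple attached to a single pair.
\end{definition}

This definition involves no algebraic geometry. The proof below shows that union of families is a coproduct in $\cL$. The evident square exhibiting $S^{2w-k}$ as the suspension of $S^{2w-k-1}$ gives a square in $\cL$. For a functor $G\colon\cL^{\mathrm{op}}\to\Spc$ preserving finite products, it induces a map
\begin{equation}\label{eq:loop}
G(L_{k,w})\to\Omega G(L_{k+1,w}).
\end{equation}
We call $G$ a \emph{$p$-complete loop-preserving model} if all the maps \eqref{eq:loop} are equivalences, and the homotopy groups of the spaces $G(L_{k,w})$ are derived $p$-complete. Models of this kind are studied in general in \cite{Balderrama}.

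\begin{theorem}\label{thm:model}
The category $\cN$ is equivalent to the category of $p$-complete loop-preserving models of $\cL$. The model attached to $A\in\cN$ takes the value $\Map(\Sigma^{-k}T^w,A)$ on $L_{k,w}$.
\end{theorem}
\begin{proof}
We first embed $\cL$ in $\cN$. By (C2) we have $\Be\cO(\cX)\simeq\cO^{\mathrm{top}}(\cX)$. Writing $\hat A=\cO(\Spec A)$, we get a functor
\[ t\colon\cN\to\cT,\qquad A\mapsto(\Spec A,\ \Be A,\ \Be A\to\Be\hat A). \]
The functor $\Be\colon\cN\to\CAlg$ has a right adjoint $\rho$. Since $\Be$ commutes with the free algebra functors, $\rho$ commutes with the forgetful functors. By (C2), the underlying object of $\rho\Be A$ is therefore $A[\tau^{-1}]$. If $A$ is coconnective, then the fiber of $A\to\hat A$ is $\tau$-periodic by Proposition \ref{prop:points}. So $A\simeq\hat A\times_{\rho\Be\hat A}\rho\Be A$ in $\cN$. Using \eqref{eq:adjunction}, we find for every $A'\in\cN$ that
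\[ \Map_\cN(A',A)\simeq\Map(\Spec A,\Spec A')\times_{\Map(\Be A',\Be\hat A)}\Map(\Be A',\Be A)=\Map_\cT(tA',tA). \]
Thus $t$ is fully faithful on coconnective algebras. The algebras $\NSym(\bigvee_i\Sigma^{-k_i}T^{w_i})$ are coconnective by Lemma \ref{lem:cellular}, and $t$ takes them to the triples which define $\cL$. So we may identify $\cL$ with the full subcategory of $\cN$ on these free algebras.

The restricted Yoneda functor $y\colon\cN\to\mathcal{P}_\Sigma(\cL)$ is conservative, lands in the $p$-complete loop-preserving models, and has a left adjoint $\lambda$. It remains to show that the unit $G\to y\lambda G$ is an equivalence for every such model $G$. Write $G$ as a sifted colimit of representables $yA_i$, so that $\lambda G=\colim_iA_i$. Using uncompleted colimits of spectra, put
\[ G_{k,w}=\colim_i\tau_{\ge-k}\map(T^w,A_i),\qquad G_w=\colim_kG_{k,w}=\colim_i\map(T^w,A_i). \]
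Sifted colimits in $\cN$ are computed in $\cC$, so $\map(T^w,\lambda G)$ is the $p$-completion of $G_w$. The functor $\Omega^\infty$ preserves sifted colimits of connective spectra, so $G(L_{k,w})\simeq\Omega^\infty\Sigma^kG_{k,w}$. The loop condition now says that $G_{k,w}\simeq\tau_{\ge-k}G_{k+1,w}$. Hence $G_{k,w}\simeq\tau_{\ge-k}G_w$. By the condition on homotopy groups, $G_w$ is already $p$-complete. Therefore
\[ G(L_{k,w})\simeq\Omega^\infty\Sigma^kG_w\simeq\Map(\Sigma^{-k}T^w,\lambda G)=(y\lambda G)(L_{k,w}). \qedhere \]
\end{proof}

\appendix
\section{Some formal properties of extended powers}\label{app}

In this appendix nothing is completed. Let $R$ be $\1$ or $\MGL$. We work with $R$-modules in $\SH(\CC)$, with their $R$-linear smash products and norms. For $G\subset\Sigma_m$, the extended power of \cite{colimits} is
\begin{equation}\label{eq:colimit}
D_G(E)=\colim\ q_\sharp f_\otimes(E_Y).
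\end{equation}
The colimit runs over smooth varieties $q\colon S\to\Spec\CC$ equipped with a $G$-torsor, and $f\colon Y\to S$ is the associated cover of degree $m$. We use the following facts from \cite[\S\S4--6]{colimits}.
\begin{enumerate}[(D1)]
\item The functor $D_G$ preserves sifted colimits. Products of groups correspond to smash products of these functors, and wreath products to composites.
\item There is a natural map $(E^{\wedge m})_{hG}\to D_G(E)$. For $R=\1$ its Betti realization is an equivalence.
\item For $H\subset G$ there is a transfer $D_G\to D_H$. Its composite with $D_H\to D_G$ acts on each term of \eqref{eq:colimit} by the transfer of $1$ along the cover of $S$ with fiber $G/H$.
\end{enumerate}
The free normed algebra is $\bigvee_mD_m$, and it is graded by $m$; see \cite[Theorem 3.10]{Mackey} and \cite[Example 13.19]{norms}. By (D2) it realizes to the free $\Ei$-ring. Finally, the distributivity law for norms gives
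\begin{equation}\label{eq:sum}
D(E\vee E')\simeq D(E)\vee D(E')\vee\bigvee E^{\wedge i}\wedge E'^{\wedge p-i},
\end{equation}
with one summand for each free $C_p$-orbit of words of length $p$ in $E$ and $E'$; see \cite[\S2]{BHahn}. The map in (D2) is the identity on these last summands.

The next two lemmas are essentially contained in \cite[\S12]{norms} and \cite[\S3]{BHahn}.

\begin{lemma}\label{lem:nil}
Let $S$ be a smooth variety, and let $x$ lie in $[\1_S,\1_S]$ or in $\MGL^{2j,j}(S)$. If $x$ vanishes at every geometric point of $S$, then it is nilpotent.
\end{lemma}
\begin{proof}
Let $K$ be a residue field of $S$. The ring $\MGL^{2*,*}(K)$ is the Lazard ring \cite{Hoyois}. The ring $[\1_K,\1_K]$ is $\mathrm{GW}(K)$ \cite{Morel}, and its elements of rank zero are nilpotent because $-1$ is a square in $K$. In either case $x$ is nilpotent over $K$. Pullback to the residue fields is conservative \cite[Proposition B.3]{norms}, so $R_S[x^{-1}]=0$. As $\1_S$ is compact, $x$ is nilpotent.
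\end{proof}

\begin{lemma}\label{lem:localization}
Let $v=p$, or let $R=\MGL$ and $v\in\pi_{2j,j}\MGL$. Then $D(E[v^{-1}])\simeq D(E)[v^{-1}]$.
\end{lemma}
\begin{proof}
The functor $f_\otimes$ is symmetric monoidal and preserves filtered colimits. So $f_\otimes(E_Y[v^{-1}])$ is obtained from $f_\otimes(E_Y)$ by inverting $f_\otimes(v)$. Using the Thom isomorphism if $R=\MGL$, we view $f_\otimes(v)$ as a class on $S$ of the same degree as $v^p$. The two classes agree when $f$ is split, so they differ by a nilpotent class by Lemma \ref{lem:nil}. Hence inverting $f_\otimes(v)$ is the same as inverting $v$. Now use \eqref{eq:colimit}.
\end{proof}

\begin{lemma}\label{lem:cofiber}
Let $X\to Y\to Z$ be a cofiber sequence. Then the fiber of $D(Y)/D(X)\to D(Z)$ is a finite extension of objects $X^{\wedge i}\wedge Z^{\wedge p-i}$ with $0<i<p$.
\end{lemma}
\begin{proof}
Let $\Phi(E)$ be the cofiber of $(E^{\wedge p})_{hC_p}\to D(E)$. The functor $\Phi$ preserves sifted colimits by (D1), and finite sums by \eqref{eq:sum}. So it is exact. The fiber in question is therefore unchanged if we replace $D$ by $(-)^{\wedge p}_{hC_p}$. For the latter functor, use the equivariant filtration of $Y^{\wedge p}$ induced by $X\to Y$. Its layers, other than the first and the last, are induced from finite sums of the objects $X^{\wedge i}\wedge Z^{\wedge p-i}$.
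\end{proof}

\begin{lemma}\label{lem:sylow}
After $p$-completion, $D_m(E)$ is a natural retract of a finite smash product of iterates $D\circ\dots\circ D(E)$, the empty iterate being allowed. The functors $D$, $D_m$ and $\NSym$ preserve $p$-adic equivalences.
\end{lemma}
\begin{proof}
A Sylow $p$-subgroup $H\subset\Sigma_m$ is a product of iterated wreath powers of $C_p$. By (D1), $D_H$ is a smash product of iterates of $D$. By (D3) and Lemma \ref{lem:nil}, the composite $D_m\to D_H\to D_m$ acts on each term of \eqref{eq:colimit} by $[\Sigma_m:H]$ plus a nilpotent class. So it is a $p$-adic equivalence, which proves the first claim. By Lemmas \ref{lem:localization} and \ref{lem:cofiber}, $D$ preserves maps with $p$-periodic cofiber. The rest follows from the first claim.
\end{proof}

In particular the $p$-completion of $\NSym$ is a monad on $\SH(\CC)^\wedge_p$, and its algebras are the $p$-complete normed spectra. This justifies the conventions of the main text.

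\end{document}
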